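\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Zhat}{\widehat{\mathbb Z}}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
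\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title[An Absolute Birational Anabelian Theorem for Curves]{An Absolute Birational Anabelian Theorem for Curves over Infinite Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study over which fields $k$ the function field of a curve is determined by its absolute Galois group. We prove that this is the case whenever $k\neq\Qbar$ is obtained from a number field by finitely many, possibly infinite, Galois extensions. The abstract group then also determines $k$, even when the absolute Galois group of $k$ is free. In the opposite direction, we construct non-isomorphic Hilbertian fields $k$ and $k'$ such that $k(t)$ and $k'(t)$ have isomorphic absolute Galois groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Birational anabelian geometry asks when a field $K$ can be recovered from its absolute Galois group $G_K$. For the function field of a curve over $k$, this is possible if $k$ is finite or a number field, by theorems of Uchida~\cite{uchida} and Pop~\cite{pop-birational}. It is impossible for $k=\Qbar$, where $G_K$ is free of countable rank~\cite{douady}. We consider the fields between these extremes and show that, among the Galois extensions of number fields, $\Qbar$ is the only exception. We also show that the statement does not extend to all Hilbertian fields.

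All base fields have characteristic zero. A \textbf{function field} $K|k$ is a finitely generated extension of transcendence degree one in which $k$ is relatively algebraically closed. We write $\Delta_K=G_{K\overline k}$ for the kernel of $G_K\to G_k$. We call a field $k$ \textbf{subnormal} if it is not algebraically closed and there is a tower
\begin{equation}\label{eq-tower}
F=F_0\subseteq F_1\subseteq\dots\subseteq F_r=k
\end{equation}
of possibly infinite Galois extensions $F_{i+1}|F_i$, where $F$ is either finitely generated over $\bQ$, or finitely generated and transcendental over an algebraically closed field. Examples are the maximal abelian and the maximal solvable extension of a number field or of $\bC(s)$, and the field $\bQ^{\rm tr}$ of totally real numbers.

\begin{thmalpha}\label{thm-absolute}
Let $K|k$ and $K'|k'$ be function fields with $k$ and $k'$ algebraic over $\bQ$. If $k$ is subnormal, then the natural map
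$$\Isom(\overline{K'}|K',\overline K|K)\longrightarrow\Isom(G_K,G_{K'})$$
is bijective.
\end{thmalpha}

On the left are the field isomorphisms $\sigma:\overline{K'}\to\overline K$ with $\sigma(K')=K$, and $\sigma$ is sent to $g\mapsto\sigma^{-1}g\sigma$. On the right are all isomorphisms of profinite groups. In particular, for $k$ as in the theorem, the group $G_{k(t)}$ determines $k$ among all algebraic extensions of $\bQ$, and
$$\Out(G_{k(t)})\cong\PGL(2,k)\rtimes\Aut(k).$$
The group $G_k$ is not enough for this. For instance, all finite extensions of $\bQ^{\rm tr}(\sqrt{-1})$ have a free absolute Galois group of countable rank \cite{fried-voelklein,pop-large}.

At the end of Section~\ref{sec-local} we deduce Theorem~\ref{thm-absolute} from the following statement, in which the geometric subgroup is part of the data and the field $k'$ is arbitrary.

\begin{thmalpha}\label{thm-main}
Let $K|k$ and $K'|k'$ be function fields, and assume that some algebraic extension of $k$ is subnormal. Then the natural map
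$$\Isom(\overline{K'}|K'|k',\overline K|K|k)\longrightarrow\Isom\bigl((G_K,\Delta_K),(G_{K'},\Delta_{K'})\bigr)$$
is bijective.
\end{thmalpha}

Here the field isomorphisms are required to map $k'$ onto $k$, and the group isomorphisms to map $\Delta_K$ onto $\Delta_{K'}$. Nothing is assumed about the induced isomorphism $G_k\cong G_{k'}$.

Koenigsmann has put forward the idea that $G_{k(t)}\to G_k$ should encode $k$ for very general fields $k$. Every subnormal field has a Hilbertian finite extension, so Hilbertianity is a natural candidate for a sufficient condition. It turns out not to be one.

\begin{thmalpha}\label{thm-counter}
\leavevmode
\begin{enumerate}
\item There are non-isomorphic countable Hilbertian fields $k$ and $k'$ such that
$(G_{k(t)},\Delta_{k(t)})\cong(G_{k'(t)},\Delta_{k'(t)})$.
\item Let $C$ and $C'$ be complete nonsingular curves over $\Qbar$ of the same genus. There is a countable Hilbertian field $k\supseteq\Qbar$ such that $G_{k(C)}\cong G_{k(C')}$ over $G_k$.
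\end{enumerate}
\end{thmalpha}

The closest earlier results are those of Mochizuki and Tsujimura. Mochizuki treats isomorphisms over $G_k$ for sub-$p$-adic fields~\cite{mochizuki-local}. He also recovers $K|k$ from $(G_K,\Delta_K)$ when $k$ is Kummer-faithful, that is, when semi-abelian varieties over finite extensions of $k$ have no nonzero divisible points (\cite{mochizuki-topics}, Theorem~1.11). Tsujimura~\cite{tsujimura} treats isomorphisms over $G_k$ for a class of fields containing the cyclotomic extensions of number fields, in which abelian varieties still have no nonzero divisible points. These hypotheses fail for the maximal solvable extension of $\bQ$, over which the multiplicative group and all CM elliptic curves have divisible groups of points. For a class of infinite number fields which are determined by their own absolute Galois groups, see~\cite{mst}.

As in \cite{mochizuki-topics,tsujimura}, we evaluate Kummer classes of functions on decomposition groups. We detect these groups by a theorem of Koenigsmann~\cite{koenigsmann}. The field structure comes from the fundamental theorem of projective geometry, following Bogomolov and Tschinkel~\cite{bt}, in the form given by L\"udtke~\cite{luedtke}. Two new steps lie in between. First, although there may be many divisible points, a large subgroup of $G_k$ fixes all of them (Proposition~\ref{prop-divisible}). Second, a commutator in this subgroup suffices to transport a pencil of divisors from one curve to the other (Lemma~\ref{lem-three}).

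\section{Divisible Points over Subnormal Fields}

The goal of this section is Proposition~\ref{prop-divisible}. We begin with the Galois theory of subnormal fields.

\begin{defi}
A profinite group is \textbf{wide} if every finite group is a continuous quotient of one of its closed subgroups.
\end{defi}

It suffices to test this on alternating groups of large degree. Hence, if $H$ is wide and $H_1$ is a closed normal subgroup, then $H_1$ or $H/H_1$ is wide. In particular, open subgroups of wide groups are wide. A wide group is non-abelian, and all its Sylow subgroups are infinite.

\begin{lem}\label{lem-linear}
The group $\GL(d,\Zhat)$ is not wide.
\end{lem}

\begin{proof}
A non-abelian finite simple subquotient of $\GL(d,\Zhat)$ is a subquotient of some $\GL(d,\bF_p)$. For a prime $q\neq p$, every $q$-subgroup of $\GL(d,\bF_p)$ is monomial over $\overline{\bF}_p$, so it is generated by $d+d!$ elements. But large alternating groups contain both $(\bZ/2)^m$ and $(\bZ/3)^m$ with $m>d+d!$.
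\end{proof}

By Artin--Schreier theory, finite subgroups of an absolute Galois group have order at most two, and an infinite absolute Galois group has no nontrivial finite normal subgroup. We also use two facts on Hilbertian fields. Every proper finite extension of a Galois extension of a Hilbertian field is Hilbertian (Weissauer; \cite{fj}, Theorem~13.9.1), and a Hilbertian field has no nontrivial henselian valuation (\cite{fj}, Lemma~15.5.4).

\begin{lem}\label{lem-subnormal}
Let $k$ be subnormal.
\begin{enumerate}
\item Some finite extension of $k$ is Hilbertian.
\item Finite extensions of $k$ are subnormal, and so are Galois extensions other than $\overline k$.
\item Every nontrivial closed normal subgroup of $G_k$ is wide and is not topologically finitely generated.
\item No finite extension of $k$ has a nontrivial henselian valuation.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (a) by induction on the length of~\eqref{eq-tower}. The field $F$ is Hilbertian. Let $r>0$ and let $E$ be a Hilbertian finite extension of $F_{r-1}$. The group $G_k$ is a nontrivial normal subgroup of the infinite group $G_{F_{r-1}}$, so it is infinite. Thus $kE$ has a proper finite extension, and this is Hilbertian because $kE|E$ is Galois.

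If $a\in\overline k$, then $k(a)\neq\overline k$ by (a), and the tower of the $F_i(a)$ shows that $k(a)$ is subnormal. The rest of (b) holds by definition. A subgroup as in (c) therefore has an open subgroup with Hilbertian fixed field. This proves (c), as a Hilbertian field has infinitely many quadratic extensions and has all symmetric groups as Galois groups. Finally, (d) follows from (a) and (b), since henselian valuations remain henselian in algebraic extensions.
\end{proof}

Let $A$ be the product of an abelian variety and $\mathbb G_m$ over a field $F$. Consider the $\bQ$-vector space
$$\widetilde A=\Hom(\bQ,A(\overline F))$$
with its action of $G_F$. The elements $\xi$ with $\xi(1)=0$ form the Tate module $TA\cong\Zhat^d$. For a closed subgroup $H\leq G_F$, let $\widetilde A^{(H)}$ be the space of elements fixed by some open subgroup of~$H$.

\begin{lem}\label{lem-descent}
Suppose that $H$ acts trivially on $\widetilde A^{(H)}$. Let $N$ be a closed normal subgroup of $H$ which acts trivially on $TA$. Then $N$ acts trivially on $\widetilde A^{(N)}$.
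\end{lem}

\begin{proof}
Let $\xi\in\widetilde A^{(N)}$ and $\tau\in N$. Choose an open normal subgroup $H_1$ of $H$ such that $H_1$ fixes $\xi(1)$ and $H_1\cap N$ fixes $\xi$. For $g\in H_1$ we have $g\xi-\xi\in TA$ and $g^{-1}\tau^{-1}g\tau\in H_1\cap N$. Therefore
$$g\tau\xi=\tau g\xi=\tau\xi+(g\xi-\xi).$$
This says that $\eta=\tau\xi-\xi$ is fixed by $H_1$. By assumption $\eta$ is then fixed by $H$, so $\tau^m\xi=\xi+m\eta$ for all $m\geq1$. Taking $m$ with $\tau^m\in H_1$ gives $m\eta=0$, hence $\eta=0$.
\end{proof}

\begin{prop}\label{prop-divisible}
Assume that some algebraic extension of $k$ is subnormal. Let $J$ be an abelian variety over $k$ and $A=J\times\mathbb G_m$. Then there is a wide closed subgroup $N\leq G_k$ which acts trivially on $\widetilde A^{(G_k)}$.
\end{prop}

\begin{proof}
We are free to replace $k$ by an algebraic extension, since this can only enlarge $\widetilde A^{(G_k)}$. So let $k$ be subnormal with tower~\eqref{eq-tower}. We may also replace all $F_i$ by their composita with a finite extension of $F$, and thus assume that $J$ is defined over $F$.

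We claim that after another such replacement $G_F$ acts trivially on $\widetilde A^{(G_F)}$. This space is the union of the $\Hom(\bQ,A(E))$ with $E|F$ finite. If $F$ is finitely generated over $\bQ$, the union is zero, because $J(E)$ is finitely generated and $E^\times$ is the product of a finite and a free abelian group. In the other case, $F$ is finitely generated over an algebraically closed field $k_0$. Then $E^\times/k_0^\times$ is free abelian. By the Lang--N\'eron theorem~\cite{conrad}, $J(E)/B_E(k_0)$ is finitely generated, where $B_E$ is the largest abelian subvariety of $J_E$ that comes from $k_0$. So every homomorphism $\bQ\to A(E)$ has values in $B_E(k_0)\times k_0^\times$. The $B_E$ grow with $E$ and have bounded dimension. After enlarging $F$ they all equal $B_F$, and the claim follows.

Let $N_i$ be the kernel of the action of $G_{F_i}$ on $TA$. In the chain $G_F\geq N_0\geq\dots\geq N_r$, each group is normal in the preceding one. Repeated use of Lemma~\ref{lem-descent} shows that $N=N_r$ acts trivially on $\widetilde A^{(N)}\supseteq\widetilde A^{(G_k)}$. The group $G_k$ is wide, while $G_k/N$ is not by Lemma~\ref{lem-linear}. Hence $N$ is wide.
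\end{proof}

\section{Detecting Decomposition Groups}\label{sec-local}

Our next goal is to match the points of the two curves. Let $K|k$ be a function field with complete nonsingular model $C$. Let $\cV$ be the set of nontrivial valuations of $\overline K$ which are trivial on $k$, up to equivalence. They have rank one, and $\Delta_K\backslash\cV=C(\overline k)$. For $v\in\cV$, let $D_v\leq G_K$ be the decomposition group and $I_v=D_v\cap\Delta_K\cong\Zhat$ the inertia group. The quotient $D_v/I_v$ is the stabiliser in $G_k$ of the point below $v$, so it is open. For $K'|k'$ we use the same notation with primes.

By a theorem of F.~K.~Schmidt (\cite{ep}, Theorem~4.4.1), a field which is not algebraically closed has at most one henselian valuation of rank one. It follows that
\begin{equation}\label{eq-schmidt}
D_v\cap D_w=1\qquad\text{for distinct }v,w\in\cV.
\end{equation}
We need the following part of Koenigsmann's characterisation of tamely branching valuations.

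\begin{thm}[\cite{koenigsmann}; \cite{ep}, Theorem~5.4.3]\label{thm-koenigsmann}
Let $L$ be a field and $\ell$ a prime. Suppose that a Sylow $\ell$-subgroup of $G_L$ is not virtually procyclic and has a nontrivial abelian closed normal subgroup. Then $L$ has a nontrivial henselian valuation of residue characteristic different from~$\ell$. \qed
\end{thm}

If $G_L$ is an extension of a wide group by $\Zhat$, the hypothesis holds for every $\ell$. Indeed, a Sylow $\ell$-subgroup is then an extension of an infinite group by $\bZ_\ell$.

Now suppose that we are given an isomorphism of pairs as in Theorem~\ref{thm-main}. We use it to identify
\begin{equation}\label{eq-identify}
\Pi=G_K=G_{K'},\qquad\Delta=\Delta_K=\Delta_{K'},\qquad G=G_k=G_{k'}.
\end{equation}
By Lemma~\ref{lem-subnormal}, the group $G$ is wide and no finite extension of $k$ has a nontrivial henselian valuation.

\begin{prop}\label{prop-local}
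There is a unique bijection $\cV'\to\cV$, $v'\mapsto v$, with $D_{v'}=D_v$. It is $\Pi$-equivariant.
\end{prop}

\begin{proof}
Let $v'\in\cV'$ and let $L\subseteq\overline K$ be the fixed field of $D_{v'}$. By Theorem~\ref{thm-koenigsmann}, $L$ has a nontrivial henselian valuation. Its restriction to the relatively algebraically closed subfield $L\cap\overline k$ is henselian. This subfield is finite over $k$, so the restriction is trivial. Hence $D_{v'}\subseteq D_v$ for some $v\in\cV$, and $I_{v'}\subseteq I_v$. Closed subgroups of a procyclic group are characteristic, so $D_v$ normalises $I_{v'}$. By~\eqref{eq-schmidt} for $K'$, it fixes $v'$. Thus $D_{v'}=D_v$. Again by~\eqref{eq-schmidt}, this defines an equivariant injection $\cV'\to\cV$, and it is the only such map.

Suppose that it is not surjective. Choose an open subgroup $\Delta_1\leq\Delta$, corresponding to curves $Y$ over $\overline k$ and $Y'$ over $\overline{k'}$, such that $Y'$ has positive genus. The valuations not in the image are those above a nonempty set $S\subseteq Y(\overline k)$. Divide $\Delta_1$ by the closed subgroup generated by all $I_{v'}\cap\Delta_1$. Computing the quotient on either side gives
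$$\pi_1(Y')\cong\varprojlim_{S_0}\pi_1(Y\setminus S_0),$$
where $S_0$ runs through the nonempty finite subsets of $S$. The groups $\pi_1(Y\setminus S_0)$ are free, so $H^2(-,\bZ/2)$ vanishes on the right. It does not vanish on the left, a contradiction.
\end{proof}

Over algebraic base fields, a similar argument also recovers the geometric subgroup.

\begin{proof}[Proof of Theorem~\ref{thm-main} $\Rightarrow$ Theorem~\ref{thm-absolute}]
Every field isomorphism $K'\to K$ maps $k'$ onto $k$, as these are the subfields of algebraic numbers. It remains to show that if we identify $G_K=G_{K'}$ by any isomorphism, then $\Delta_K=\Delta_{K'}$.

Let $v\in\cV$ and let $L'\subseteq\overline{K'}$ be the fixed field of $D_v$. For every prime $\ell$, Theorem~\ref{thm-koenigsmann} gives a nontrivial henselian valuation $w_\ell$ on $L'$ of residue characteristic different from $\ell$. As $L'$ has transcendence degree one over $\bQ$, the rank of $w_\ell$ is finite. Its coarsening of rank one is henselian, hence independent of $\ell$ by Schmidt's theorem. This coarsening must have residue characteristic zero, so it is trivial on $k'$. Thus $D_v\subseteq D_{v'}$ for some $v'\in\cV'$.

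In particular $D_{v'}$ is wide, and so is $G_{k'}$. We can therefore repeat the argument with $K$ and $K'$ exchanged. In view of~\eqref{eq-schmidt}, the two families of decomposition groups coincide.

Let $D_v=D_{v'}$. The image of $I_{v'}$ in $D_v/I_v$ is procyclic and normal, hence trivial by Lemma~\ref{lem-subnormal}. So $\Delta_{K'}\to G_k$ kills all inertia groups and factors through the geometric fundamental group of $C'$. Its image is topologically finitely generated and normal, hence trivial by the same lemma. This shows $\Delta_{K'}\subseteq\Delta_K$.

The normal subgroup $\Delta_K/\Delta_{K'}$ of $G_{k'}$ meets the open subgroup $D_{v'}/I_{v'}$ in $I_v/I_{v'}$. Since $I_v$ and $I_{v'}$ are both isomorphic to $\Zhat$, their quotient is a product of finite cyclic $\ell$-groups, one for each prime $\ell$. By Artin--Schreier it has order at most two. So $\Delta_K/\Delta_{K'}$ is a finite normal subgroup of the infinite group $G_{k'}$, and is trivial.
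\end{proof}

\section{Detecting Pencils}

We keep the identifications~\eqref{eq-identify} and put
$$\Omega=\overline k,\qquad\Omega'=\overline{k'},\qquad M=K\Omega,\qquad M'=K'\Omega'.$$
By Proposition~\ref{prop-local} we may identify $\cV=\cV'$. Then $X=\Delta\backslash\cV$ is the $G$-set of geometric points of both curves, and functions in $M$ and in $M'$ have divisors on $X$. For a nonconstant function $f$, we denote its fibre over $t$, counted with multiplicities, by $f^*(t)$. This section proves the following.

\begin{prop}\label{prop-pencil}
For every nonconstant $f\in M'$ there is a nonconstant $h\in M$ with
$$\{f^*(t)\mid t\in\bP^1(\Omega')\}=\{h^*(s)\mid s\in\bP^1(\Omega)\}.$$
\end{prop}

Every open subgroup $\Delta_1\leq\Delta$ has the form $\Pi_1\cap\Delta$ with $\Pi_1$ open in $\Pi$, and the fixed fields of $\Pi_1$ again satisfy the hypothesis of Theorem~\ref{thm-main}. So whatever we prove for $X$ also holds for $X_1=\Delta_1\backslash\cV$. The ramification indices of $X_1\to X$ are the numbers $(I_v:I_v\cap\Delta_1)$. The pullback of divisors is therefore the same on both sides.

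We first compare roots of unity. Let $\Lambda=\varprojlim\mu_n(\Omega)$ and $\Lambda'=\varprojlim\mu_n(\Omega')$. The action on the roots of a uniformiser gives isomorphisms $\iota_v:I_v\to\Lambda$ and $\iota_v':I_v\to\Lambda'$.

\begin{lem}\label{lem-cyclotome}
The isomorphism $\epsilon_v=\iota_v\circ(\iota'_v)^{-1}:\Lambda'\to\Lambda$ is independent of $v$ and $G$-equivariant.
\end{lem}

\begin{proof}
We have $\epsilon_{gv}=g\epsilon_vg^{-1}$ for $g\in\Pi$. So $\epsilon_v=\epsilon_P$ depends only on the point $P\in X$ below $v$, and equivariance follows from independence. A continuous homomorphism $\chi:\Delta\to\Lambda$ restricts on $I_v$ to $a_P\iota_v$ for some $a_P\in\Zhat$, its residue at $P$. By the presentation of the fundamental group of a punctured curve, a finitely supported family $(a_P)$ occurs as a family of residues exactly when $\sum a_P=0$. The same holds on the primed side.

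For $P\neq Q$, choose $\chi':\Delta\to\Lambda'$ with residue $1$ at $P$, residue $-1$ at $Q$ and residue zero elsewhere. The nonzero residues of $\epsilon_P\chi'$ are $1$ and $-\epsilon_P\epsilon_Q^{-1}$. Hence $\epsilon_P=\epsilon_Q$.
\end{proof}

We identify $\mu_n(\Omega')=\mu_n(\Omega)$ in this way. For an open subgroup $U\leq G$ with preimage $\Pi_U\leq\Pi$, put $k_U=\Omega^U$ and $K_U=M^U$, and likewise with primes. The Kummer descriptions of $H^1(\Pi_U,\mu_n)$ and $H^1(U,\mu_n)$ give isomorphisms
$$\theta_n:K_U'^\times/n\longrightarrow K_U^\times/n,\qquad\theta_n:k_U'^\times/n\longrightarrow k_U^\times/n.$$
They are compatible with change of $n$ and $U$ and with the action of $G$. For $f\in K_U'^\times$, restriction to the inertia groups shows that
\begin{equation}\label{eq-divisor}
\dv\theta_n(f)\equiv\dv f\pmod n.
\end{equation}
Suppose that $U$ fixes the point $P$ below $v$. A class in $K_U^\times/n$ whose order at $P$ vanishes modulo $n$ has a value at $P$ in $k_U^\times/n$. The restriction of the class to $D_v\cap\Pi_U$ is the inflation of this value from $U$. Inflation is injective on $H^1$, so
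\begin{equation}\label{eq-value}
\theta_n(f)(P)=\theta_n(f(P))\qquad\text{if }f(P)\neq0,\infty.
\end{equation}

Let $J$ be the Jacobian of $C$. For $f\in M'^\times$, choose $U$ fixing $f$ and representatives $w_n\in K_U^\times$ of $\theta_n(f)$. By~\eqref{eq-divisor} we can form the divisors
$$E_n=\tfrac1n(\dv f-\dv w_n)$$
of degree zero. Their classes in $J(\Omega)$ do not depend on the choices, and $m[E_{mn}]=[E_n]$. Setting $c(f)(1/n)=[E_n]$, we obtain a $G$-equivariant homomorphism
$$c:M'^\times\longrightarrow\Hom(\bQ,J(\Omega)).$$
If $c(f)=0$, then $[E_1]=0$. So there is a function $f^\natural\in M^\times$, unique up to a constant factor, with $\dv f^\natural=\dv f$.

Fix a subgroup $N\leq G$ as in Proposition~\ref{prop-divisible} for $A=J\times\mathbb G_m$.

\begin{lem}\label{lem-kummer}
Let $f\in M'^\times$.
\begin{enumerate}
\item We have $c(\tau f/f)=0$ for all $\tau\in N$.
\item If $c(f)=0$ and $P,Q\in X$ satisfy $f(P)=f(Q)\neq0,\infty$, then $N$ fixes $f^\natural(P)/f^\natural(Q)$.
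\end{enumerate}
\end{lem}

\begin{proof}
The element $c(f)$ is fixed by the stabiliser of $f$, which is open in $G$. Hence it is fixed by $N$, and (a) follows.

For (b), choose $U$ fixing $f$, $f^\natural$, $P$ and $Q$. The divisor $E_n$ is $U$-invariant and principal on $C_\Omega$. By Hilbert's Theorem~90 it is the divisor of some $u_n\in K_U^\times$. Thus $f^\natural=a_nw_nu_n^n$ with $a_n\in k_U^\times$. By~\eqref{eq-value}, the values $f^\natural(P)$ and $f^\natural(Q)$ have the same class $a_n\theta_n(f(P))$ in $k_U^\times/n$. So their quotient $r$ has an $n$th root in $k_U$ for every $n$. The sets of these roots are finite, so there is a compatible system of them, that is, an element $\xi\in\Hom(\bQ,k_U^\times)$ with $\xi(1)=r$. As $\xi$ is fixed by $U$, it is fixed by~$N$.
\end{proof}

We would like the quotient in (b) to equal $1$. This can be arranged by using a commutator.

\begin{lem}\label{lem-three}
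Let $f\in M'$ be nonconstant, with reduced fibres over $0$, $1$ and $\infty$. Then there is $h\in M$ with $h^*(t)=f^*(t)$ for $t=0,1,\infty$.
\end{lem}

\begin{proof}
Let $d=\deg f$. Let $N_1$ be an open subgroup of $N$ fixing $f$ and all points of the three fibres. It is wide, so it contains a commutator $\tau_0\neq1$ of two of its elements. Choose $a\in\Omega'$ with $\tau_0a\neq a$; in particular $a\notin\bQ$. For $\tau\in N_1$ put
$$f_\tau=\frac{\tau(f-a)}{f-a}=\frac{f-\tau a}{f-a}.$$
Then $c(f_\tau)=0$ by Lemma~\ref{lem-kummer}(a). On each of the three fibres, $f_\tau$ is constant with a finite nonzero value.

Let $P$ and $Q$ lie in the same one of these fibres, and put $r(\tau)=f_\tau^\natural(P)/f_\tau^\natural(Q)$. The identity $f_{\tau\tau'}=f_\tau\cdot\tau(f_{\tau'})$ and Lemma~\ref{lem-kummer}(b) give
$$r(\tau\tau')=r(\tau)\cdot\tau(r(\tau'))=r(\tau)\,r(\tau').$$
So $r:N_1\to\Omega^\times$ is a homomorphism, and $r(\tau_0)=1$.

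It follows that $h=f_{\tau_0}^\natural$ is constant on each of the three fibres. Its divisor is $f^*(\tau_0a)-f^*(a)$, so it has degree $d$. Each of the three fibres consists of $d$ distinct points and is therefore a full fibre of $h$. We conclude by composing $h$ with a M\"obius transformation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-pencil}]
After a M\"obius transformation we may assume that $f^*(0)$ and $f^*(\infty)$ are reduced. Let $t\in\Omega'^\times$, let $m$ be a common multiple of the multiplicities in $f^*(t)$, and adjoin to $M'$ an element $y$ with
$$y^m=1-f/t.$$
As $f$ has a simple pole, this gives a cyclic cover $\pi:X_1\to X$ of degree $m$. At a point of multiplicity $e$ in $f^*(t)$ or $f^*(\infty)$, its ramification index is $m/e$. So the fibres
$$y^*(0)=\tfrac1m\pi^*f^*(t),\qquad y^*(\infty)=\tfrac1m\pi^*f^*(\infty)$$
are reduced. The fibre $y^*(1)$ is reduced too, and $\pi$ maps it bijectively onto $f^*(0)$.

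By Lemma~\ref{lem-three} for $X_1$, the corresponding cyclic extension of $M$ contains a function $u$ with the same fibres over $0,1,\infty$ as $y$. The Galois group of the cover preserves $\dv u$, so it multiplies $u$ by $m$th roots of unity. Hence $h_t=u^m$ lies in $M$. It has divisor $f^*(t)-f^*(\infty)$ and takes the value $1$ at all points of $f^*(0)$. Counting degrees, we find
$$\dv(1-h_t)=f^*(0)-f^*(\infty).$$
So every $1-h_t$ is a constant multiple of $h=1-h_1$, and the zero divisor $f^*(t)$ of $h_t$ is a fibre of $h$. Thus all fibres of $f$ are fibres of $h$. They cover $X$, so $h$ has no others.
\end{proof}

\section{Proof of the Main Theorem}

We regard $M^\times/\Omega^\times$ both as the group of principal divisors and as the projective space of the $\Omega$-vector space $M$. The following consequence of the fundamental theorem of projective geometry combines the two structures.

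\begin{lem}[\cite{luedtke}, Lemma~6.4]\label{lem-projective}
Let $M|\Omega$ and $M'|\Omega'$ be field extensions of degree at least three. Let $\varphi:M'^\times/\Omega'^\times\to M^\times/\Omega^\times$ be an injective group homomorphism which maps lines onto lines. Then $\varphi$ is induced by a unique field embedding $M'\to M$ which maps $\Omega'$ onto $\Omega$. \qed
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
With the identifications~\eqref{eq-identify}, we have to show that there is exactly one $\Pi$-equivariant isomorphism $\overline{K'}\to\overline K$ mapping $\Omega'$ onto $\Omega$. Such an isomorphism automatically maps $K'$ onto $K$ and $k'$ onto $k$.

By Proposition~\ref{prop-pencil}, the divisor of a function in $M'^\times$ is the divisor of a function in $M^\times$. This gives an injective homomorphism $\varphi:M'^\times/\Omega'^\times\to M^\times/\Omega^\times$. For $f$ nonconstant, the line through the classes of $g$ and $gf$ consists of the divisors
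$$\dv g+f^*(t)-f^*(\infty),\qquad t\in\bP^1(\Omega').$$
Choose $h$ as in Proposition~\ref{prop-pencil}, normalised so that $h^*(\infty)=f^*(\infty)$. Then the same set of divisors is the line through $\varphi(g)$ and $\varphi(g)h$. By Lemma~\ref{lem-projective}, there is a unique embedding $\sigma_\Delta:M'\to M$ which maps $\Omega'$ onto $\Omega$ and preserves divisors. The associated morphism of curves is bijective on points. In characteristic zero this forces $\sigma_\Delta$ to be an isomorphism.

In the same way, each open subgroup $\Delta_1\leq\Delta$ gives a unique isomorphism $\sigma_{\Delta_1}$ between its two fixed fields which preserves constants and divisors. Let $\Delta_2\leq\Delta_1$ be open, and let $f\in\overline{K'}^\times$ be fixed by $\Delta_1$. The pullback of divisors is the same on both sides, so $\sigma_{\Delta_2}(f)$ is a constant multiple of $\sigma_{\Delta_1}(f)$. By uniqueness, $\sigma_{\Delta_2}$ extends $\sigma_{\Delta_1}$. In the limit we obtain an isomorphism
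$$\sigma:\overline{K'}\longrightarrow\overline K.$$
It is the only isomorphism that maps $\Omega'$ onto $\Omega$ and induces the bijection $\cV'\to\cV$ of Proposition~\ref{prop-local}. This bijection is equivariant, so $g\sigma g^{-1}=\sigma$ for all $g\in\Pi$.

Conversely, any equivariant isomorphism mapping $\Omega'$ onto $\Omega$ sends each $v'\in\cV'$ to a valuation with the same decomposition group. It therefore induces the same bijection and equals $\sigma$.
\end{proof}

\section{Counterexamples over Hilbertian Fields}

It remains to prove Theorem~\ref{thm-counter}. We match the points of the two curves by a back-and-forth argument, enlarging the base fields without changing their absolute Galois group.

In this section $G=G_{\Qbar(s)}$. By~\cite{douady}, this is a free profinite group on generators $g_1,g_2,\dots$ converging to $1$.

\begin{defi}
A \textbf{$G$-field} is a countable field $E\supseteq\Qbar$ with a faithful action of $G$ which has open stabilisers and is trivial on $\Qbar$.
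\end{defi}

The extension $E|E^G$ is then Galois with group $G$. So an algebraically closed $G$-field $\Omega$ gives a field $k=\Omega^G$ with $G_k=G$.

\begin{lem}\label{lem-extend}
Let $\Omega\subseteq E$ be $G$-fields with $\Omega$ algebraically closed. Then the action extends to make $\overline E$ a $G$-field. If $E$ is the function field of a connected pro-\'etale cover of a smooth $\Omega$-variety, the extension can be chosen so that
\begin{equation}\label{eq-generic}
\overline{\bQ(u)}\not\subseteq\overline E^{\,G}\qquad\text{for all }u\in\overline E\setminus\Omega.
\end{equation}
\end{lem}

\begin{proof}
As $G$ is free, the surjection $\Gal(\overline E|E^G)\to G$ has a continuous homomorphic section, and its value at $g_1$ can be any lift of $g_1$. For the second claim, enumerate the elements of $\overline E\setminus\Omega$. We construct the lift on an increasing chain of finite extensions of $E$.

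Suppose that it has been defined as an embedding $E_1\to\overline E$, and let $u$ be the next element. After enlarging $E_1$ we have $u\in E_1$. The field $E_1$ is again the function field of a connected pro-\'etale cover of a smooth variety $Y$, and we may assume that $u$ is a smooth morphism $Y\to\mathbb A^1$. Choose $a\in\bQ$ in its image. Adjoining $\sqrt{u-a}$ ramifies along the fibre over $a$, so $\sqrt{u-a}\notin E_1$. The embedding thus has two extensions to $E_1(\sqrt{u-a})$, and we choose one which moves $\sqrt{u-a}$. In the limit we get a lift of $g_1$ that gives~\eqref{eq-generic}.
\end{proof}

Let $C$ and $C'$ be complete nonsingular curves over $\Qbar$ of the same genus. Remove three points from each to obtain affine hyperbolic curves $V$ and $V'$. Let $V_m\subseteq V^m$ be the affine variety of $m$-tuples of distinct points. A sequence of distinct points of $V(\bC)$ gives compatible base points on the $V_m$, and hence compatible universal pro-\'etale covers $\Spec R_m$.

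The group $\Gamma_m=\pi_1(V_m/\mathfrak S_m)$ acts on $R_m$. Let $\Gamma_{m,n}\leq\Gamma_{m+n}$ be the preimage of $\mathfrak S_m\times\mathfrak S_n$. It acts on $R_m\subseteq R_{m+n}$ through a surjection $\Gamma_{m,n}\to\Gamma_m$. For every geometric fibre $Z$ of $V_{m+n}\to V_m$, the homotopy sequence for configuration spaces (\cite{mt}, \S2) gives an exact sequence
\begin{equation}\label{eq-homotopy}
1\longrightarrow\pi_1(Z)\longrightarrow\Gamma_{m,n}\longrightarrow\Gamma_m\longrightarrow1.
\end{equation}
We define $V'_m$ and $R'_m$ in the same way, transporting the base points by a homeomorphism $V(\bC)\to V'(\bC)$. By the Riemann existence theorem, this homeomorphism identifies the groups $\Gamma_m$ and $\Gamma_{m,n}$ for the two curves, together with the maps between them and the inertia groups along the diagonals.

Let $\Omega$ be an algebraically closed $G$-field and $\rho:G\to\Gamma_m$ a continuous homomorphism. A \textbf{configuration with monodromy $\rho$} is a $\Qbar$-homomorphism $x:R_m\to\Omega$ with
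$$g\circ x=x\circ\rho(g)\qquad\text{for all }g\in G.$$
Its \textbf{support} is the numbered set $S\subseteq V(\Omega)$ of the coordinates of the point of $V_m$ below $x$. This set is $G$-stable. Conversely, any point $x$ above a $G$-stable set $S$ is a configuration for a unique $\rho$, because $\Gamma_m$ acts simply transitively on the points above $S$.

\begin{lem}\label{lem-forth}
Let $x:R_m\to\Omega$ and $x':R'_m\to\Omega'$ be configurations with the same monodromy, and let $P\in V(\Omega)$. After enlarging $\Omega'$ by an extension satisfying~\eqref{eq-generic}, one can extend $x$ and $x'$ to configurations $y$ and $y'$ with the same monodromy such that $P$ lies in the support of~$y$.
\end{lem}

\begin{proof}
Add the $G$-orbit of $P$ to the support of $x$, and choose a point $y:R_{m+n}\to\Omega$ above the resulting tuple which extends $x$. Its monodromy $\rho^+$ has values in $\Gamma_{m,n}$ and lifts the monodromy of $x$. Hence $G$ acts on
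$$R'_{m+n}\otimes_{R'_m,\,x'}\Omega'$$
by $\rho^+(g)\otimes g$. By~\eqref{eq-homotopy}, this is the coordinate ring of the universal cover of a geometric fibre of $V'_{m+n}\to V'_m$. So it is a domain, and its fraction field $E$ is a $G$-field to which both parts of Lemma~\ref{lem-extend} apply. The natural map $y':R'_{m+n}\to\overline E$ extends $x'$ and has monodromy $\rho^+$.
\end{proof}

\begin{lem}\label{lem-limit}
Let $\Omega$ and $\Omega'$ be algebraically closed $G$-fields with fixed fields $k$ and $k'$. Let $(x_i)$ and $(x'_i)$ be sequences of configurations, each extending its predecessor, whose supports $S_i$ and $S'_i$ exhaust $V(\Omega)$ and $V'(\Omega')$. If $x_i$ and $x'_i$ have the same monodromy for all $i$, then $G_{k(C)}\cong G_{k'(C')}$ over $G$.
\end{lem}

\begin{proof}
Put $m=|S_i|$. The curve $V_k\setminus S_i$ is the fibre of $V_{m+1}/\mathfrak S_m\to V_m/\mathfrak S_m$ over the $k$-point $S_i$. Comparing its homotopy sequence with~\eqref{eq-homotopy} gives
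$$\pi_1(V_k\setminus S_i)\cong\Gamma_{m,1}\times_{\Gamma_m}G,$$
where $G$ maps to $\Gamma_m$ by the monodromy. The inertia groups of the $j$th point of $S_i$ correspond to those along the diagonal on which the $j$th and the last coordinate agree. The same description holds for $V'$. So the set $\mathcal I_i$ of isomorphisms
$$\pi_1(V_k\setminus S_i)\longrightarrow\pi_1(V'_{k'}\setminus S'_i)$$
over $G$ which match the inertia groups of the $j$th points, for every $j$, is nonempty.

The two geometric fundamental groups are free of finite rank at least two. In particular they have trivial centre, so restriction identifies $\mathcal I_i$ with the set of isomorphisms between them which respect these inertia groups and the outer actions of $G$. This is a closed subset of a profinite set. Dividing by the inertia groups of the new points defines continuous maps $\mathcal I_{i+1}\to\mathcal I_i$. By compactness the inverse limit is nonempty. Any of its elements gives the required isomorphism, since $G_{k(C)}=\varprojlim\pi_1(V_k\setminus S_i)$.
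\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-counter}]
For (a), take $C=C'=\bP^1$. Let $\Omega'_0=\overline{\bQ(s)}$ with its natural action of $G$. Let $z$ be a further variable, and let $G$ act on the fraction field of $\Omega'_0\otimes_{\Qbar}\overline{\bQ(z)}$ through the first factor. By Lemma~\ref{lem-extend}, its algebraic closure becomes a $G$-field $\Omega_0$.

Starting with these fields and the empty configurations, we build chains $(\Omega_i)$ and $(\Omega'_i)$, with configurations of equal monodromy, by two kinds of steps. A step of the first kind applies Lemma~\ref{lem-forth} to a point on either side. A step of the second kind takes a smooth geometrically integral variety $Y$ over $\Omega_i^G$ and applies Lemma~\ref{lem-extend} to $E=\Omega_i(Y)$, or does the same on the primed side. This gives $Y$ a rational point over the new fixed field. All fields are countable, so we can order the steps in such a way that every point and every variety occurring at some stage is eventually treated.

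Let $\Omega$ and $\Omega'$ be the unions, with fixed fields $k$ and $k'$. Lemma~\ref{lem-limit} gives an isomorphism $G_{k(t)}\cong G_{k'(t)}$ over $G$. The fields $k$ and $k'$ are pseudo algebraically closed, and their absolute Galois group is free of countable rank. By Roquette's theorem (\cite{fj}, 27.3.3), such fields are Hilbertian. The field $k$ contains $\overline{\bQ(z)}$. On the other hand, $(\Omega'_0)^G=\Qbar(s)$ and all steps satisfy~\eqref{eq-generic}, so $\Qbar$ is the only algebraically closed subfield of $k'$. Hence $k\not\cong k'$.

For (b), carry out the same construction for the given curves with a single chain of fields $\Omega_i=\Omega'_i$, starting from $\overline{\bQ(s)}$.
\end{proof}

\end{document}
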